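# The sharp range of the Airy approximation for the Plancherel measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the first $k$ rows of a Plancherel random partition of $N$ with the $k$ largest points of the Airy process, scaled and rounded to the lattice. We prove that their total variation distance is of exact order $\min(1,k^{5/3}N^{-1/3})$ for all $k$ and $N$. Thus the limit theorem conjectured by Baik, Deift and Johansson holds in total variation precisely when $k=o(N^{1/5})$. For fixed $k$ we obtain a uniform asymptotic expansion of the joint distribution function to all orders in $N^{-1/3}$. For the first row this proves a conjecture of Forrester and Mays, and removes the hypotheses from Bornemann's expansions of the distribution and its moments. Both results rest on a de-Poissonization theorem for arbitrary bounded functions of the long rows.

## 1. Introduction and results

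The *Plancherel measure* $\mathbb P_N$ gives a partition $\lambda$ of $N$ the mass $(f^\lambda)^2/N!$, where $f^\lambda$ counts the standard tableaux of shape $\lambda$. Under $\mathbb P_N$, the row $\lambda_1$ is distributed as the length of a longest increasing subsequence of a uniform permutation. Choosing $N$ from a Poisson law of mean $\alpha$ gives the *Poissonized* measure $\mathbb P^\alpha$.

Let $a_1>a_2>\cdots$ be the *Airy process*, the determinantal process with kernel
$$A(\xi,\eta)=\int_0^\infty \mathrm{Ai}(\xi+r)\mathrm{Ai}(\eta+r)\,dr=\frac{\mathrm{Ai}(\xi)\mathrm{Ai}'(\eta)-\mathrm{Ai}'(\xi)\mathrm{Ai}(\eta)}{\xi-\eta},$$
and put $F(t_1,\dots,t_k)=\mathbb P[a_j\le t_j,\ j\le k]$. For fixed $k$,
$$\lim_{N\to\infty}\mathbb P_N[\lambda_j\le 2\sqrt N+t_jN^{1/6},\ j\le k]=F(t_1,\dots,t_k).\tag{1.1}$$
Baik, Deift and Johansson treated the first two rows, [BDJ1], [BDJ2]. The general case is due to Okounkov [Ok], Borodin, Okounkov and Olshanski [BOO], and Johansson [Jo, Theorem 1.4]. Convergence of moments was added in [BDR].

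Quantitative work has concentrated on $k=1$. Baik and Jenkins [BJ] found the first correction in the Poissonized problem and obtained the error $O(N^{-1/6}\sqrt{\log N})$ for fixed $N$. Forrester and Mays [FM] conjectured a correction of order $N^{-1/3}$. Bornemann [Bo] derived an expansion in powers of $N^{-1/3}$, for bounded $t$, under a "tameness hypothesis" on the complex zeros of the Poissonized distribution. Under a further hypothesis on the tails he also expanded the mean and the variance.

Recently Xia [Xi], working on a log-concavity conjecture of Chen, controlled the Poissonized distribution of $\lambda_1$ at complex $\alpha$ directly from its representation as a unitary group integral. That argument could replace our Lemma 4.1 for the events $\{\lambda_1\le l\}$, but it is specific to them.

For *uniform* random partitions, Fristedt [Fr] described the joint law of the $o(N^{1/4})$ largest parts. We know of no counterpart for the Plancherel measure, and our main result provides one. Set
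$$d(N,k)=d_{\rm TV}\Big((\lambda_j-j)_{j\le k},\ \big(\lfloor 2\sqrt N+N^{1/6}a_j\rfloor\big)_{j\le k}\Big),\qquad \lambda\sim\mathbb P_N,$$
where $d_{\rm TV}$ is the largest difference between the probabilities of an event.

**Theorem 1.1.** *There are absolute constants $c,C>0$ such that, for all $N,k\ge1$,*
$$c\min(1,k^{5/3}N^{-1/3})\le d(N,k)\le C\min(1,k^{5/3}N^{-1/3}).\tag{1.2}$$
*If $N\to\infty$ and $k/N^{1/5}\to\infty$, then $d(N,k)\to1$.*

For fixed $k$ this is a local limit theorem with the optimal rate. We do not determine the limit of $d(N,k)$ when $k/N^{1/5}$ tends to a positive constant. Poissonization itself is harmless in a much larger range, $k=o(\sqrt N)$.

**Theorem 1.2.** *For all $N,k\ge1$, the laws of $(\lambda_1,\dots,\lambda_k)$ under $\mathbb P_N$ and under $\mathbb P^\alpha$ with $\alpha=N$ are at total variation distance at most $Ck^{2/3}N^{-1/3}$.*

These two theorems are proved in Section 6. For fixed $k$ we can refine (1.1) to all orders.

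**Theorem 1.3.** *Fix $k$. There are bounded smooth functions $F_0=F,F_1,F_2,\dots$ on $\{t_1\ge\dots\ge t_k\}$ such that, for every $m\geq 0$,*
$$\mathbb P_N[\lambda_j-j<l_j,\ j\le k]=\sum_{r=0}^mN^{-r/3}F_r(t)+O(N^{-(m+1)/3}),\qquad t_j=\frac{l_j-2\sqrt N}{N^{1/6}},\tag{1.3}$$
*uniformly over all integers $l_1\ge\dots\ge l_k$. With $\partial_j=\partial/\partial t_j$,*
$$F_1=-\frac1{60}\sum_jt_j^2\partial_jF-\frac1{24}\sum_j\partial_j^2F-\frac{67}{120}\Big(\sum_j\partial_j\Big)^2F.\tag{1.4}$$

For $k=1$ we get $F_1=-\frac1{60}t^2F'-\frac35F''$, the formula found in [Bo]. We bypass the tameness hypothesis and do not prove it.

**Corollary 1.4.** *Every moment of $N^{-1/6}(\lambda_1-\frac12-2\sqrt N)$ under $\mathbb P_N$ has a complete asymptotic expansion in powers of $N^{-1/3}$. In particular,*
$$\mathbb E_N\lambda_1=2\sqrt N+N^{1/6}\,\mathbb Ea_1+\tfrac12+\tfrac1{60}N^{-1/6}\,\mathbb Ea_1^2+O(N^{-1/2}).$$

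Theorem 1.3 and its corollary are proved in Section 5. Sections 2 and 3 contain general bounds for determinantal processes and estimates for the discrete Bessel kernel. Section 4 treats de-Poissonization.

Throughout, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert–Schmidt norms. The positive constants $c,C$ may change from line to line. They are absolute, except for a dependence on the order of an expansion and, in Section 5, on $k$.

## 2. Determinantal processes and total variation

Let $W$ be countable and let $L$ be a trace class operator on $\ell^2(W)$. For finite $S\subset W$, let $\mu_L(S)$ be the coefficient of $\prod_{x\in S}z_x$ in $\det(I+(z-1)L)$. It is an entire function of $L$. If $0\le L\le I$, then $\mu_L$ is the law of the determinantal process with kernel $L$, see [So].

A *weight* is a function $z:W\to[\frac12,2]$. For a complex measure $\nu$ on finite sets or multisets, write
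$$\|\nu\|_z=\sum_S|\nu(S)|\prod_{x\in S}z_x .$$

We use the following observation twice. Let $V,\tilde V$ be matrices of the same size whose rows are indexed by a finite set containing $W$. Let $Z$ be diagonal, with entries $z_x$ on $W$ and $1$ elsewhere. Write the polynomial $\det(\tilde V^*ZV)$ as $\sum_S\nu(S)\prod_{x\in S}z_x$. The Cauchy–Binet formula and the Cauchy–Schwarz inequality give, for every weight,
$$\|\nu\|_z\le\det(V^*ZV)^{1/2}\det(\tilde V^*Z\tilde V)^{1/2}.\tag{2.1}$$

**Lemma 2.1.** *Let $0\le K,K'\le I$ be trace class, let $H$ be any trace class operator, and let $z$ be a weight. Then*
$$\|\mu_{K+H}\|_z\le\exp\big(\operatorname{tr}(z-1)K+7\|H\|_1\big),\tag{2.2}$$
$$\|\mu_{K'}-\mu_K\|_z\le e^7\|K'-K\|_1\max\big(e^{\operatorname{tr}(z-1)K},e^{\operatorname{tr}(z-1)K'}\big).\tag{2.3}$$

Unweighted bounds of the type (2.3) are known: see [MM] for counting statistics and [BMEL] for free fermion states. We need the weights, and also non-Hermitian $H$.

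*Proof.* By Fatou's lemma it suffices to prove (2.2) for finite $W$. Factor $H=H_1H_2^*$ with $\|H_i\|_2^2=\|H\|_1$, and put $a=K^{1/2}H_1$, $b=K^{1/2}H_2$. Define
$$V=\begin{pmatrix}K^{1/2}&H_1\\(I-K)^{1/2}&0\\-b^*&I\\b^*&0\\0&H_1\end{pmatrix},\qquad \tilde V=\begin{pmatrix}K^{1/2}&H_2\\(I-K)^{1/2}&0\\-a^*&I\\-a^*&0\\0&-H_2\end{pmatrix},$$
with the first block row indexed by $W$. Then $\tilde V^*V=I$, and the upper left block of $V\tilde V^*$ is $K+H$. Hence $\det(\tilde V^*ZV)=\det(I+(z-1)(K+H))$.

Put $R=I+K^{1/2}(z-1)K^{1/2}\ge\frac12$. The diagonal blocks of $V^*ZV$ are $R+2bb^*$ and $I+H_1^*(z+1)H_1$. By Fischer's inequality,
$$\det(V^*ZV)\le\det R\cdot e^{4\|b\|_2^2+3\|H_1\|_2^2}\le e^{\operatorname{tr}(z-1)K+7\|H\|_1}.$$
The same bound holds for $\tilde V$, so (2.1) gives (2.2).

For (2.3), let $H=K'-K$. Estimate the derivative of $\rho\mapsto\mu_{K+\rho H}$ at each $\rho\in[0,1]$ by Cauchy's formula on a circle of radius $1/\|H\|_1$, using (2.2). ∎

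Next we round a continuous process. Let $U\subset\mathbb R$ be a disjoint union of intervals, called *cells*, indexed by $W$. Functions on $W$ are identified with functions that are constant on cells. Let $\iota:\ell^2(W)\to L^2(U)$ send each basis vector to the normalized indicator of its cell, and put $\Pi=\iota\iota^*$.

**Lemma 2.2.** *Let $0\le K\le I$ be trace class on $L^2(U)$. Put $\bar K=\iota^*K\iota$ and $\delta=\operatorname{tr}(I-\Pi)K$. Let $\nu$ be the law of the multiset of cell labels of the determinantal process with kernel $K$. Then*
$$\|\nu-\mu_{\bar K}\|_z\le4\delta\big(e^{\operatorname{tr}(z-1)K}+e^{\operatorname{tr}(z-1)\bar K}\big).\tag{2.4}$$
*If $f:W\to\mathbb C$ satisfies $|f|\le\frac12$, then*
$$|\log\det(I+fK)-\log\det(I+f\bar K)|\le\delta.\tag{2.5}$$

*Proof.* In each cell choose an orthonormal basis that starts with the constant function. In this basis $K$ is the kernel of a determinantal process $\Xi$ on $W\times\{0,1,\dots\}$. The projection of $\Xi$ to $W$ has generating function $\det(I+(z-1)K)$, and so has law $\nu$. The part $\Xi_0$ of $\Xi$ in $W\times\{0\}$ has law $\mu_{\bar K}$.

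For a site $p$ and a function $-\frac12\le g\le1$ of the sites, differentiation of the generating function gives
$$\mathbb E\Big[1_{p\in\Xi}\prod_\Xi(1+g)\Big]=(1+g_p)\det(I+gK)\big[K^{1/2}(I+K^{1/2}gK^{1/2})^{-1}K^{1/2}\big]_{pp}\le4K_{pp}e^{\operatorname{tr}gK}.$$
Take $g=z-1$ and $g=(z-1)\Pi$, and sum over $p\notin W\times\{0\}$. This bounds the weighted probability of $\Xi\ne\Xi_0$ and proves (2.4).

For (2.5), let $f_\rho=f\Pi+\rho f(I-\Pi)$, $0\le\rho\le1$. The derivative of $\log\det(I+f_\rho K)$ is
$$\operatorname{tr}\big[(I+K^{1/2}f_\rho K^{1/2})^{-1}K^{1/2}(I-\Pi)f(I-\Pi)K^{1/2}\big],$$
and its modulus is at most $\delta$. ∎

## 3. The discrete Bessel kernel and the Airy kernel

By [Jo, Theorem 1.3 and (3.31)] or [BOO], the set $X=\{\lambda_j-j\}_{j\ge1}$ is a determinantal process on $\mathbb Z$ under $\mathbb P^\alpha$, with kernel
$$B^\alpha(x,y)=\sum_{r\ge1}J_{x+r}J_{y+r}=\sqrt\alpha\,\frac{J_xJ_{y+1}-J_{x+1}J_y}{x-y},\qquad J_n=J_n(2\sqrt\alpha).\tag{3.1}$$
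For $\alpha>0$ the translates of $(J_n)$ are orthonormal, so $B^\alpha$ is an orthogonal projection. From now on,
$$u=\sqrt N,\qquad\varepsilon=N^{-1/6},\qquad B=B^N,\qquad\xi_x=\varepsilon(x+\tfrac12-2u).$$
The cell of $x$ is $[\xi_x-\varepsilon/2,\xi_x+\varepsilon/2)$, so the cell label of $a_j$ is $\lfloor2\sqrt N+N^{1/6}a_j\rfloor$. Put $\bar A=\iota^*A\iota$. For $T\ge1$ let
$$W_T=\{x:\xi_x\ge-T\},\qquad s=1/T,\qquad\theta=\varepsilon\sqrt T,\qquad e_s(x)=e^{s\xi_x}.$$
Note that $e_s\ge e^{-1}$ on $W_T$.

We work on the line $\Gamma=\{\omega=s+iq\}$ with measure $dq/2\pi$, and on its part $\Gamma_\varepsilon$ where $|q|\le\pi/\varepsilon$. Define
$$\Phi_\varepsilon(\omega)=2\varepsilon^{-3}(\sinh\varepsilon\omega-\varepsilon\omega),\qquad g_\varepsilon=e^{\Phi_\varepsilon},\qquad\psi_\varepsilon(w)=\frac{\varepsilon}{2\sinh(\varepsilon w/2)}=\varepsilon\sum_{r\ge1}e^{-\varepsilon(r-1/2)w}.$$
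Their limits are $\Phi_0=\omega^3/3$ and $\psi_0(w)=1/w=\int_0^\infty e^{-rw}dr$. Since $1-\cos x\ge2x^2/\pi^2$ on $[-\pi,\pi]$,
$$|g_\varepsilon(\omega)|\le e^{1-q^2/(3T)}\tag{3.2}$$
on $\Gamma_\varepsilon$, and the same holds for $g_0$ on $\Gamma$. Any $g$ obeying this bound has $\|\omega^pg\|\le C_pT^{p/2+1/4}$ in $L^2$. The generating function of the Bessel functions gives, for complex $v$,
$$J_n(2u+2v)=\varepsilon\int_{\Gamma_\varepsilon}g_\varepsilon(\omega)e^{2v\sinh\varepsilon\omega-\varepsilon(n-2u)\omega}\frac{dq}{2\pi}.\tag{3.3}$$

Let $\mathcal Eg(\xi)=\int e^{-\xi\omega}g(\omega)\frac{dq}{2\pi}$, so that $\mathrm{Ai}=\mathcal Eg_0$. For $g\in L^2(\Gamma_\varepsilon)$ let $\mathcal E_\varepsilon g(x)=\varepsilon^{1/2}\mathcal Eg(\xi_x)$. By Parseval's formula, $e^{s\xi}\mathcal E$ and $e_s\mathcal E_\varepsilon$ are isometries.

Write $[g]_\varepsilon$ for the operator with kernel $g(\omega)\psi_\varepsilon(\omega+\bar\omega')\overline{g(\omega')}$. Then
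$$B=\mathcal E_\varepsilon[g_\varepsilon]_\varepsilon\mathcal E_\varepsilon^*,\qquad A=\mathcal E[g_0]_0\mathcal E^*.\tag{3.4}$$
The series and the integral for $\psi$ express $[g]_\varepsilon$ as a superposition of rank one operators. As $\psi_\varepsilon(2s)\le T/2$, this gives, also for $\varepsilon=0$,
$$\|[g]_\varepsilon-[h]_\varepsilon\|_1\le\tfrac T2\|g-h\|\,(\|g\|+\|h\|).\tag{3.5}$$

**Lemma 3.1.** *For all $N\ge1$ and $T\ge1$,*
$$\|e_s(B-\bar A)e_s\|_1+\operatorname{tr}\big[e_s^2(I-\Pi)A\big]\le C\varepsilon^2T^{5/2}.$$

*Proof.* Let $\chi$ be the indicator of $|q|\le1/\varepsilon$. The operator $e_s\iota^*\mathcal E$ has bounded norm. On $L^2(\Gamma_\varepsilon)$ it equals $e_s\mathcal E_\varepsilon\sigma$, where $\sigma(\omega)=\sinh(\varepsilon\omega/2)/(\varepsilon\omega/2)$. Both $1-\chi$ and $\chi(\sigma-1)$ are $O(\varepsilon^2|\omega|^2)$. By (3.5) we may therefore insert $\chi$ in both formulas (3.4) and then delete $\sigma$, at a cost $O(\varepsilon^2T^{5/2})$. It remains to compare $[\chi g_\varepsilon]_\varepsilon$ with $[\chi g_0]_0$. On the support of $\chi$ we have $|\varepsilon\omega|\le\sqrt2$.

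First, $\psi_\varepsilon(w)-\psi_0(w)=\sum_{j\ge1}c_j\varepsilon^{2j}w^{2j-1}$ with $|c_j|\le C36^{-j}$. Expanding $(\omega+\bar\omega')^{2j-1}$ into monomials, each of which gives a rank one operator, we get
$$\|[\chi g_\varepsilon]_\varepsilon-[\chi g_\varepsilon]_0\|_1\le C\varepsilon^2\|\omega g_\varepsilon\|\|g_\varepsilon\|\sum_j(8/36)^j\le C\varepsilon^2T.$$

Second, let $\Psi=\Phi_\varepsilon-\Phi_0$ and $g=\chi e^{\Phi_0+\rho\Psi}$ for $0\le\rho\le1$. This function obeys (3.2). The kernel of $\partial_\rho[g]_0$ is $g(\omega)\overline{g(\omega')}$ times
$$\frac{\Psi(\omega)+\Psi(\bar\omega')}{\omega+\bar\omega'}=\sum_{j\ge2}\frac{2\varepsilon^{2j-2}}{(2j+1)!}\sum_{p=0}^{2j}(-1)^p\omega^p\bar\omega'^{\,2j-p}.$$
In each monomial, bound all but four of the factors by $\sqrt2/\varepsilon$. The trace norm is then at most $C\varepsilon^2\max_{p\le4}\|\omega^pg\|\|\omega^{4-p}g\|\le C\varepsilon^2T^{5/2}$.

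Finally, Poincaré's inequality on each cell gives
$$\operatorname{tr}[e_s^2(I-\Pi)A]\le C\varepsilon^2\int_0^\infty\|e^{s\xi}\mathrm{Ai}'(\xi+r)\|^2dr=C\varepsilon^2\frac T2\|\omega g_0\|^2\le C\varepsilon^2T^{5/2}.\qquad∎$$

**Lemma 3.2.** *If $v\in\mathbb C$ and $|v|\le1/\theta$, then the restriction of $B^{(u+v)^2}-B$ to $W_T$ has trace norm at most $C$.*

*Proof.* On $\Gamma_\varepsilon$ we have $|2v\sinh\varepsilon\omega|\le C|\omega|/\sqrt T$. Thus (3.2), (3.3) and Parseval's formula give
$$\sum_{n\in W_T}|J_n(2u+2v)|^2\le C\varepsilon\sqrt T=C\theta.$$
The relation $2J_n'=J_{n-1}-J_{n+1}$ makes the derivative of the series (3.1) telescope:
$$\partial_vB^{(u+v)^2}(x,y)=J_xJ_{y+1}+J_{x+1}J_y.$$
On $W_T$ this has trace norm at most $C\theta$. Integrate from $0$ to $v$. ∎

Let $n_T$ be the trace of $A$ over the cells of $W_T$. Since $A(\xi,\xi)\sim|\xi|^{1/2}/\pi$ as $\xi\to-\infty$, we have $cT^{3/2}\le n_T\le CT^{3/2}$. By Lemma 3.1 we can fix $c_0\le\frac12$ such that
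$$\text{for }1\le T\le c_0\varepsilon^{-2},\text{ the traces of }B\text{ and }\bar A\text{ over }W_T\text{ lie in }[0.99\,n_T,\,1.01\,n_T].\tag{3.6}$$

## 4. De-Poissonization

We write $\mathbb E_{\rm Po}$ for $\mathbb E^\alpha$ with $\alpha=N$. We write $\mathbb E_{\rm Ai}$ for the expectation when $X$ is replaced by the multiset of cell labels of the Airy process. By Stirling's formula,
$$\mathbb P_N\le Cu\,\mathbb P_{\rm Po}.\tag{4.1}$$

**4.1. The size of the partition.** The next lemma shows that $|\lambda|$ is smoothly distributed even when all the long rows are given. The idea is to conjugate by an operator which acts only in the bulk, and which therefore commutes with every function of the long rows.

**Lemma 4.1.** *If $G$ depends only on $X\cap[u,\infty)$ and $|G|\le1$, then*
$$\big|\mathbb E_{\rm Po}[Ge^{i\tau|\lambda|}]\big|\le Ce^{-cu|\tau|},\qquad|\tau|\le\pi.$$

*Proof.* We may assume that $u$ is large and $\tau\ge0$. Let $E=[-L,L]\cap\mathbb Z$. Once $L\ge|\lambda|$ we have $\sum_{x\in X\cap E}x=|\lambda|-L(L+1)/2$. It is therefore enough to bound, uniformly in large $L$, the total variation norm of
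$$\nu(S)=\mathbb E_{\rm Po}\Big[1_{X\cap W=S}\prod_{x\in X\cap E}e^{i\tau x}\Big],\qquad W=E\cap[u,\infty).$$

Let $K$ be the restriction of $B$ to $E$. Let $V_0$ be the isometry with block rows $K^{1/2}$ and $(I-K)^{1/2}$, the first indexed by $E$. Let $D$ be diagonal, equal to $e^{i\tau x/2}$ on $E$ and to $1$ on the second block. The generating polynomial of $\nu$ is $\det(V_0^*DZDV_0)$.

Put $h(x)=(1-2|x|/u)_+$. Let $M$ be the Hermitian matrix whose only nonzero entries, in the first block, are $M(x+1,x)=-ih(x)/2$ and their conjugates. It has norm at most $1$ and commutes with $Z$. Apply (2.1), with weight $1$, to $V=e^{M/2}DV_0$ and $\tilde V=e^{-M/2}D^*V_0$. This gives
$$\|\nu\|_1^2\le\det(V_0^*e^{M_+}V_0)\det(V_0^*e^{M_-}V_0),\qquad M_+=D^*MD,\quad M_-=-DMD^*.\tag{4.2}$$

We bound these determinants by a concentration inequality of the kind used in [BD]. Let $\varphi(\rho)=\log\det(V_0^*e^{\rho M_\pm}V_0)$, and let $P_\rho$ be the orthogonal projection onto the range of $e^{\rho M_\pm/2}V_0$. Then
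$$\varphi'=\operatorname{tr}P_\rho M_\pm,\qquad\varphi''=\|(I-P_\rho)M_\pm P_\rho\|_2^2.$$
Moreover,
$$(I-P_\rho)M_\pm P_\rho=(I-P_\rho)e^{\rho M_\pm/2}(I-P_0)M_\pm P_0e^{-\rho M_\pm/2}P_\rho,$$
so $\varphi''(\rho)\le e^2\varphi''(0)$ on $[0,1]$. Since $M_\pm$ is supported in $E$ and $B$ is a projection,
$$\varphi''(0)=\operatorname{tr}(BM_\pm^2-BM_\pm BM_\pm)=\tfrac12\|[B,M_\pm]\|_2^2.$$
By the first formula in (3.1), the commutator of $B$ with the shift has rank one and norm $1$. By the second, $\|[B,h]\|_2\le(2/u)\cdot2u=4$. Hence $\varphi(1)\le\varphi'(0)+C$.

For both signs, $\varphi'(0)=-\beta\sin(\tau/2)$ with $\beta=\sum_xh(x)B(x,x+1)$. The bulk limit [Jo, (3.36)], [BOO] states that $B(x,x+1)\to\sqrt{4-r^2}/2\pi$ when $x/u\to r\in(-2,2)$. As $|B(x,x+1)|\le1$, dominated convergence gives $\beta\ge cu$ for large $u$. Insert these bounds in (4.2). ∎

We now use the Poisson–Charlier expansion of analytic de-Poissonization, see [JS], [Bo]. Let
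$$b_j(N)=N!\,[\alpha^N]\,e^\alpha(\alpha-N)^j.$$
From $\sum_jb_j(N)w^j/j!=e^{-Nw}(1+w)^N$ we see that $b_j$ is a polynomial of degree at most $j/2$, with $b_0=1$, $b_1=0$ and $b_2=-N$.

**Proposition 4.2.** *Let $1\le T\le\varepsilon^{-2}/2$, and let $G$ be a function of $S=X\cap W_T$ with $|G|\le1$. Suppose that, for some $p\le1$ and some weight $z$ on $W_T$,*
$$|G(S)|\le p\,e^{-\operatorname{tr}(z-1)B}\prod_{x\in S}z_x.\tag{4.3}$$
*(The choice $p=1$, $z=1$ is always allowed.) Let $Q(\alpha)=\mathbb E^\alpha G$. Then, for every $m\geq1$,*
$$\mathbb E_NG=\sum_{j<m}\frac{b_j(N)}{j!}Q^{(j)}(N)+O(\sqrt p\,\theta^m).$$

*Proof.* The function $Q$ is entire. Analytic continuation for each $S$ shows that $Q(\alpha)=\sum_SG(S)\mu_{B^\alpha}(S)$ for complex $\alpha$, with $B^\alpha$ restricted to $W_T$. If $|\alpha-N|\le u/\theta$, the principal root satisfies $|\sqrt\alpha-u|\le1/\theta$. Hence (2.2) and Lemma 3.2 give $|Q|\le Cp$ on this disc.

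Cauchy's formula reads
$$\mathbb E_NG=\frac{N!e^N}{N^N}\int_{-\pi}^\pi e^{N(e^{i\tau}-1-i\tau)}Q(Ne^{i\tau})\frac{d\tau}{2\pi}.\tag{4.4}$$
The prefactor is $O(u)$, and the exponential has modulus at most $e^{-cu^2\tau^2}$. Replacing $Q$ by its Taylor polynomial of degree $m-1$ at $N$ yields exactly the stated sum.

For $u|\tau|\le1/(2\theta)$ the Taylor remainder is $O(p(\theta u|\tau|)^m)$, and it contributes $O(p\theta^m)$. For the other $\tau$ the Taylor polynomial obeys the same bound, so it also contributes $O(p\theta^m)$.

There remains the integrand of (4.4) for $u|\tau|>1/(2\theta)$. Its modulus is $|\mathbb E_{\rm Po}[Ge^{i\tau|\lambda|}]|$. This is at most $p$ by (4.3). It is also at most $Ce^{-cu|\tau|}$ by Lemma 4.1, because $W_T\subset[u,\infty)$. Taking the geometric mean, we get a contribution $O(\sqrt p\,e^{-c/\theta})$. ∎

**4.2. Comparison of the three processes.** Let $\#_T$ be the number of points in $W_T$.

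**Proposition 4.3.** *Let $2\le T\le c_0\varepsilon^{-2}$, and let $G$ be a function of the points in $W_T$ with $|G|\le1$. Then*
$$|\mathbb E_NG-\mathbb E_{\rm Po}G|\le C\varepsilon^2T,\qquad|\mathbb E_{\rm Po}G-\mathbb E_{\rm Ai}G|\le C\varepsilon^2T^{5/2}.\tag{4.5}$$
*If $G$ vanishes whenever $\frac12n_{T/2}<\#_{T/2}<2n_{T/2}$, then both differences are at most $C\varepsilon^2e^{-cT^{3/2}}$.*

*Proof.* The first bound is Proposition 4.2 with $m=2$. The second follows from (2.3), (2.4) and Lemma 3.1, with $z=1$.

For the last statement put $n=n_{T/2}$ and split $G$ into two parts. On $\{\#_{T/2}\le n/2\}$ use the weight equal to $\frac12$ on $W_{T/2}$ and to $1$ elsewhere; then $|G|\le2^{n/2}\prod z_x$. On $\{\#_{T/2}\ge2n\}$ use $2$ in place of $\frac12$; then $|G|\le4^{-n}\prod z_x$. By (3.6), for $K=A,\bar A,B$, the product of the numerical factor and $e^{\operatorname{tr}(z-1)K}$ is at most $e^{-n/8}$ in both cases. The same estimates therefore apply with an extra factor $e^{-n/16}$, which absorbs the powers of $T$. ∎

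Markov's inequality with the weight $\frac12$, together with (4.1), also shows that for $1\le T\le c_0\varepsilon^{-2}$,
$$\mathbb P[\#_T\le n_T/2]\le Cu\,e^{-cT^{3/2}}\qquad\text{for }\mathbb P=\mathbb P_N,\ \mathbb P_{\rm Po},\ \mathbb P_{\rm Ai}.\tag{4.6}$$

## 5. The asymptotic expansion

Fix $k$, let $t$ be as in (1.3), and put $T=\max(1,-t_k)$. For $|z_1|=\dots=|z_k|=\frac12$ and $z_{k+1}=1$, define
$$f=\sum_{j=1}^k(z_j-z_{j+1})1_{(t_j,\infty)},$$
evaluated at $\xi_x$ on the lattice. Thus $f=z_j-1$ on $(t_j,t_{j-1}]$, where $t_0=\infty$.

The event in (1.3) says that, for each $j$, fewer than $j$ points have $\xi_x>t_j$. As in [Jo, (3.39)–(3.40)], its Poissonized probability is
$$Q(\alpha)=\mathcal L\det(I+fB^\alpha),$$
where $\mathcal L$ takes a fixed finite sum of Taylor coefficients in $z$. Likewise $F=\mathcal L\det(I+fA)$. The functional $\mathcal L$ is bounded by a constant times the maximum over the torus $|z_j|=\frac12$.

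**Lemma 5.1.** *Write $\sqrt\alpha=u+y/\varepsilon$. There are functions $\mathcal D_r(t,y)$, entire in $(t,y)$, with $\mathcal D_0(t,0)=\det(I+fA)$ and the following properties, uniformly in $z$.*

(i) *For each $m$ there is $\kappa\ge1$ such that, if $\varepsilon,|y|\le(2T)^{-\kappa}$,*
$$\det(I+fB^\alpha)=\sum_{r\le m}\varepsilon^{2r}\mathcal D_r(t,y)+O(\varepsilon^{2m+2}e^{-cT^{3/2}}).$$

(ii) *For real $t_1\ge\dots\ge t_k$, each $\mathcal D_r$ and each of its derivatives at $(t,0)$ is $O(e^{-cT^{3/2}})$. If $t_k\ge0$, then $\mathcal D_r-\delta_{r0}$ and each of its derivatives is $O(e^{-t_k})$.*

*Proof.* Let $\gamma(\omega)=\exp(\frac12\Phi_\varepsilon(\omega)+y\varepsilon^{-1}\sinh\varepsilon\omega)$. We have $\varepsilon\sum_{x\ge l_j}e^{-\xi_xw}=e^{-t_jw}\psi_\varepsilon(w)$. Using (3.3) and cycling the factors, we obtain $\det(I+fB^\alpha)=\det(I+\mathcal N\mathcal M)$, where
$$\mathcal M(\omega,\omega')=\gamma(\omega)\psi_\varepsilon(\omega+\bar\omega')\gamma(\bar\omega'),$$
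$$\mathcal N(\omega,\omega')=\gamma(\bar\omega)\psi_\varepsilon(\bar\omega+\omega')\gamma(\omega')\sum_j(z_j-z_{j+1})e^{-t_j(\bar\omega+\omega')}$$
on $\Gamma_\varepsilon$. Extend these kernels by zero to $\Gamma$.

The two formulas are even in $\varepsilon$. Let $|y|\le1/T$, and allow $t$ to move by at most $1/T$ in $\mathbb C^k$. On the square $|q|,|q'|\le1/\varepsilon$, and for parameter values in $[0,\varepsilon]$, (3.2) bounds each $\varepsilon$-derivative of the kernels by
$$C(T+|q|+|q'|)^Ce^{-(q^2+q'^2)/(7T)}.$$
Outside the square, the kernels and their Taylor polynomials obey the same bound, and $\varepsilon(|q|+|q'|)\ge1$. Taylor's formula therefore holds in Hilbert–Schmidt norm. Multiplying the two expansions gives, in trace norm,
$$\mathcal N\mathcal M=\sum_{r\le m}\varepsilon^{2r}\mathcal X_r(t,y)+O(\varepsilon^{2m+2}T^C),\qquad\|\mathcal X_r\|_1\le CT^C,\tag{5.1}$$
with $\mathcal X_r$ entire in $(t,y)$.

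We claim that, for real ordered $t$,
$$|\det(I+\mathcal X_0(t,0)+H)|\le Ce^{-cT^{3/2}}\qquad\text{if }\|H\|_1\le\tfrac12T^{-3}.\tag{5.2}$$
Write $\mathcal X_0(t,0)=\mathcal N_0\mathcal P\mathcal P^*$, where $\mathcal P(\omega,r)=e^{\omega^3/6-r\omega}$, $r>0$. Both $\|\mathcal P\|^2$ and $\|\mathcal N_0\|$ are $O(T^{3/2})$. The determinant in (5.2) equals
$$\det(I+H)\det(I+\mathcal P^*(I+H)^{-1}\mathcal N_0\mathcal P)=\det(I+H)\det(I+\mathcal A^*f\mathcal A+H'),$$
where $\|H'\|_1\le C$. Here $\mathcal A:L^2(0,\infty)\to L^2(t_k,\infty)$ is the contraction with kernel $\mathrm{Ai}(\xi+r)$.

Put $R=I-\frac12\mathcal A^*\mathcal A\ge\frac12$. Since $|1+f|=\frac12$ on $(t_k,\infty)$, the Cauchy–Schwarz inequality gives
$$I+\mathcal A^*f\mathcal A=(I-\mathcal A^*\mathcal A)+\mathcal A^*(1+f)\mathcal A=R^{1/2}UR^{1/2},\qquad\|U\|\le1.$$
For trace class $H''$, the inequality $U^*U\le I$ implies $|\det(U+H'')|^2\le\exp(2\|H''\|_1+\|H''\|_1^2)$. So the determinant in (5.2) is at most $C\det R\le C\exp(-\frac12\int_{t_k}^\infty A(\xi,\xi)d\xi)$. This proves the claim.

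Define $\mathcal D_r$ as the coefficient of $w^r$ in $\det(I+\sum_{j\le m}w^j\mathcal X_j)$, for any $m\ge r$. By shifting contours in the Fredholm series, it does not depend on $s$. For $\kappa$ large, (5.1) and (5.2) bound this determinant by $Ce^{-cT^{3/2}}$ whenever $|w|$, $|y|$ and the displacement of $t$ are at most $(2T)^{-\kappa}$. Also, by (5.2) and Cauchy's estimate, the determinant is Lipschitz on the ball $\|H\|_1\le\frac14T^{-3}$, with constant $CT^3e^{-cT^{3/2}}$. The latter fact controls the remainder in (5.1). Cauchy's estimates now give (i) and the first part of (ii), after powers of $T$ are absorbed by decreasing $c$.

If $t_k\ge0$, then $s=1$ and every $\mathcal X_r$ carries a factor $O(e^{-2t_k})$. This gives the rest of (ii). ∎

*Proof of Theorem 1.3.* Suppose first that $\varepsilon\le(2T)^{-\kappa}$. Then $\theta\le\varepsilon^{1/2}$. Proposition 4.2 with $4m+4$ terms has error $O(\varepsilon^{2m+2})$. We have
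$$\frac d{d\alpha}=\frac{\varepsilon^4}{2(1+\varepsilon^2y)}\frac\partial{\partial y},$$
and $b_j(N)\varepsilon^{4j}$ is a polynomial in $\varepsilon^2$ divisible by $\varepsilon^j$. By Cauchy's estimate, the expansion in Lemma 5.1(i) may be differentiated in $y$. Collecting powers of $\varepsilon^2$ gives (1.3). Each $F_r$ is a finite linear combination of the functions $\mathcal L\partial_y^i\mathcal D_{r'}(t,0)$, independent of $m$, and $F_0=F$.

If $\varepsilon>(2T)^{-\kappa}$, we may assume $N$ is large, and then $T=-t_k\ge\frac12\varepsilon^{-1/\kappa}$. Both sides of (1.3) are smaller than any power of $\varepsilon$, by Lemma 5.1(ii) and by (4.6) applied with $\min(T,c_0\varepsilon^{-2})$.

It remains to compute $F_1$. Put $\partial=\sum_j\partial_j$ and $\mathcal D=\mathcal D_0(t,0)$. Since $\mathcal D_0(t,y)=\mathcal D(t_1-2y,\dots,t_k-2y)$, the term $-\frac N2Q''(N)$ contributes $-\frac12\partial^2F$. Thus
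$$F_1=\mathcal L\mathcal D_1(t,0)-\tfrac12\partial^2F.$$
To find $\mathcal D_1$ we use $\Phi_\varepsilon=\omega^3/3+\varepsilon^2\omega^5/60+\cdots$ and $\psi_\varepsilon(w)=w^{-1}(1-\varepsilon^2w^2/24+\cdots)$.

The correction to $\psi_\varepsilon$ in $\mathcal N$ perturbs $\mathcal N_0$ by $-\frac1{24}\sum_j\partial_j^2\mathcal N_0$. The operator $\partial_j\mathcal N_0$ has rank one, and a determinant is affine in a rank one direction. Hence this perturbation contributes $-\frac1{24}\sum_j\partial_j^2\mathcal D$.

The other corrections perturb the Airy kernel. Let $w=\omega+\omega'$, and let $\langle g\rangle$ denote the integral of $g\,e^{\omega^3/3+\omega'^3/3-\xi\omega-\eta\omega'}$ over $\Gamma^2$, so that $A=\langle1/w\rangle$. The perturbation is
$$A_1=\Big\langle\frac{\omega^5+\omega'^5}{60w}-\frac w{24}\Big\rangle.$$
On $g$, the operator $\partial_\xi$ acts as $-\omega$, and multiplication by $\xi$ acts as $\omega^2+\partial_\omega$. With $\Theta=\xi\partial_\xi\xi+\eta\partial_\eta\eta$, this gives
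$$\Theta A=-\Big\langle\frac{\omega^5+\omega'^5}w+w\Big\rangle,\qquad(\partial_\xi+\partial_\eta)^2A=\langle w\rangle.$$
Hence $A_1=-\frac1{60}\Theta A-\frac7{120}(\partial_\xi+\partial_\eta)^2A$.

Now $\Theta A$ is the first variation of $A$ under the change of variables $\xi\mapsto\xi+\rho\xi^2$, so it contributes $\sum_jt_j^2\partial_j\mathcal D$. Since $(\partial_\xi+\partial_\eta)A$ has rank one, $(\partial_\xi+\partial_\eta)^2A$ contributes $\partial^2\mathcal D$. Adding the contributions gives (1.4). ∎

*Proof of Corollary 1.4.* Take $k=1$. By Lemma 5.1(ii), $F'$ and the $F_r$ with $r\ge1$ are Schwartz functions. Formula (3.4) with $T=1$ gives $\operatorname{tr}(e_1Be_1)\le C$, so (4.1) yields $\mathbb P_N[\lambda_1>l]\le Cue^{-2t}$. With (4.6), this shows that the range $|t|>N^{1/6}$ contributes less than any power of $N$ to a moment.

On the remaining range apply (1.3), with $m$ as large as we please, and put $G=\sum_{r\le m}\varepsilon^{2r}F_r$. Up to an arbitrarily high power of $\varepsilon$, the $p$-th moment equals
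$$\sum_x\xi_x^p\big[G(\xi_x+\tfrac\varepsilon2)-G(\xi_x-\tfrac\varepsilon2)\big].$$
By Poisson summation, and to the same accuracy, this equals
$$\int\frac{(t+\varepsilon/2)^{p+1}-(t-\varepsilon/2)^{p+1}}{(p+1)\varepsilon}\,dG(t),$$
which is a polynomial in $\varepsilon^2$. For $p=1$, use $\int t\,dF_1=-\int F_1\,dt=\frac1{60}\mathbb Ea_1^2$. ∎

## 6. The first $k$ rows in total variation

**6.1. Upper bounds.** We prove Theorem 1.2 and the upper bound in (1.2) together. Choose $T_0=Ck^{2/3}\ge2$ so that $n_T\ge2k$ for all $T\ge T_0$. If $T_0>c_0\varepsilon^{-2}$, both bounds are trivial. Otherwise let $T_j=2^jT_0$, and let $j_*$ be the last index with $T_j\le c_0\varepsilon^{-2}$.

Split an event concerning the $k$ largest points according to the position of the $k$-th point.

- If it lies in $W_{T_0}$, apply (4.5) with $T=T_0$.
- If it lies in $W_{T_j}\setminus W_{T_{j-1}}$ with $1\le j\le j_*$, then $\#_{T_j/2}<k\le\frac12n_{T_j/2}$. The last part of Proposition 4.3 applies, and the sum over $j$ is $O(\varepsilon^2)$.
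- By (4.6), it lies outside $W_{T_{j_*}}$ with probability at most $Cue^{-cu}=O(\varepsilon^2)$ under each of the three laws.

The distance between $\mathbb P_N$ and $\mathbb P_{\rm Po}$ on the first $k$ rows is therefore $O(\varepsilon^2T_0)=O(k^{2/3}N^{-1/3})$. Similarly, $d(N,k)=O(\varepsilon^2T_0^{5/2})=O(k^{5/3}N^{-1/3})$. ∎

**6.2. Lower bounds.** We exhibit a linear statistic of bounded variance whose mean detects the difference between the kernels. Write $\Delta=\varepsilon^2T^{5/2}$.

**Lemma 6.1.** *There are constants $R,T_*\geq 1$ and $c_1>0$, and a Lipschitz function $0\le h_0\le1$ supported in $[-R,R]$, with the following property. If $T_*\le T\le c_1\varepsilon^{-2}$ and $Y=\sum_{x\in X}h_0(\xi_x/T)$, then*
$$D:=\mathbb E_{\rm Po}Y-\mathbb E_{\rm Ai}Y\ge c\Delta,\qquad\operatorname{Var}_{\rm Ai}Y\le C,\qquad\operatorname{Var}_{\rm Po}Y\le C(1+\Delta).$$
*If also $\Delta\le1$, then $|\mathbb E_{\rm Po}e^{i\sigma_0Y}-\mathbb E_{\rm Ai}e^{i\sigma_0Y}|\ge c\Delta$ for an absolute constant $\sigma_0$.*

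*Proof.* We first compare the means of $\sum_{x\in X}e_s(x)$. Let $I_0$ be the modified Bessel function. Parseval's formula gives $\sum_ne^{\zeta n}J_n(2u)^2=I_0(4u\sinh\frac\zeta2)$. Also $I_0(y)=e^y(2\pi y)^{-1/2}(1+\frac1{8y}+O(y^{-2}))$. Hence, for $\varepsilon^2T\le1$,
$$\sum_xe_s(x)B(x,x)=e^{-2u\varepsilon s}\frac{I_0(4u\sinh\frac{\varepsilon s}2)}{2\sinh\frac{\varepsilon s}2}=\frac{e^{s^3/12}}{2\sqrt\pi\,s^{3/2}}\Big(1+\frac{\varepsilon^2T}{16}+O(\varepsilon^2+\varepsilon^4T^2)\Big).$$

The Airy density $a(\xi)=A(\xi,\xi)$ satisfies $a'=-\mathrm{Ai}^2$, so Parseval's formula gives
$$\int e^{s\xi}a\,d\xi=s^{-1}\int e^{s\xi}|a'|\,d\xi=\frac{e^{s^3/12}}{2\sqrt\pi\,s^{3/2}}.$$
Replacing $e^{s\xi}$ by its midpoint value on each cell changes the first integral by
$$O\Big(\varepsilon^2\int e^{s\xi}(s^2a+s|a'|)\,d\xi\Big)=O(\varepsilon^2).$$
Let $\delta_x$ be the difference between the Poissonized and the Airy intensities at the site $x$. We have shown that
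$$\sum_xe^{\xi_x/T}\delta_x=\frac\Delta{32\sqrt\pi}\big(1+O(T^{-1}+\varepsilon^2T)\big).\tag{6.1}$$

Lemma 3.1, applied with $T$ and with $4T$, gives
$$\sum_x(e^{2\xi_x/T}+e^{\xi_x/(2T)})|\delta_x|\le C\Delta.$$
Multiplying $e^y$ by a Lipschitz cutoff that equals $1$ on $[1-R,R-1]$ and vanishes outside $[-R,R]$ therefore changes (6.1) by $O(e^{-R/2}\Delta)$. Fix $R$ large, and let $h_0$ be $e^{-R}$ times the truncated function. Then $D\ge c\Delta$ for suitable $T_*$ and $c_1$.

Since $A$ is a projection on $L^2(\mathbb R)$, the variance of $\sum_jh_0(a_j/T)$ is
$$\frac12\iint\big(h_0(\xi/T)-h_0(\eta/T)\big)^2A(\xi,\eta)^2\,d\xi\,d\eta.$$
Use $|\mathrm{Ai}(\xi)|\le C|\xi|^{-1/4}$ and $|\mathrm{Ai}'(\xi)|\le C(T+|\xi|)^{1/4}$, and rescale by $T$. The variance is at most
$$C\iint\Big(\frac{h_0(y)-h_0(y')}{y-y'}\Big)^2\frac{(1+|y'|)^{1/2}}{|y|^{1/2}}\,dy\,dy'<\infty.$$
Rounding adds the linear statistic of a function $\phi=O(\varepsilon/T)$ supported in $[-RT-1,\infty)$. Its variance is at most $\int\phi^2a\le C$. Thus $\operatorname{Var}_{\rm Ai}Y\le C$.

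For complex $|\sigma|\le\frac13$, the function $f=e^{\sigma h_0(\xi_x/T)}-1$ is supported in $W_{RT}$ and satisfies $|f|\le\frac12$. Along the segment from $\bar A$ to $B$, restricted to $W_{RT}$, the derivative of $\log\det(I+fK)$ is bounded by the trace norm of $B-\bar A$. By (2.5) and Lemma 3.1, the analytic function
$$\Lambda(\sigma)=\log\mathbb E_{\rm Po}e^{\sigma Y}-\log\mathbb E_{\rm Ai}e^{\sigma Y}$$
is $O(\Delta)$ on this disc. Hence $\Lambda''(0)=O(\Delta)$, which bounds $\operatorname{Var}_{\rm Po}Y$, and $\Lambda(\sigma)=D\sigma+O(\Delta|\sigma|^2)$.

If $\Delta\le1$, a small fixed $\sigma_0$ gives $c\Delta\le|\Lambda(i\sigma_0)|\le1$ and $|\mathbb E_{\rm Ai}e^{i\sigma_0Y}|\ge\frac12$. The last assertion follows. ∎

*Completion of the proof of Theorem 1.1.* Decrease $c_1$ so that $2Rc_1\le c_0$. Let $T$ be as in Lemma 6.1, and assume that $k\ge2n_{RT}$. Let $0\le G\le1$ be a function of the points in $W_{RT}$.

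The part of $G$ on $\{\#_{RT}<2n_{RT}\}$ is a function of the $k$ largest points. The other part is covered by the last statement of Proposition 4.3, with $2RT$ in place of $T$. Using also the first bound in (4.5), we get
$$|\mathbb E_{\rm Po}G-\mathbb E_{\rm Ai}G|\le d(N,k)+C\varepsilon^2T.\tag{6.2}$$

Apply (6.2) to $\frac12(1+\cos\sigma_0Y)$ and $\frac12(1+\sin\sigma_0Y)$. Since $\varepsilon^2T=\Delta T^{-3/2}$, we obtain $d(N,k)\ge c\Delta$ for $\Delta\le1$, after increasing $T_*$. Now choose
$$T=\min(c_2k^{2/3},\varepsilon^{-4/5})$$
with $c_2$ small. All the conditions on $T$ hold when $k\ge k_0$ and $N\ge N_0$, for absolute constants $k_0,N_0$. This proves the lower bound in (1.2) in that range.

In the remaining cases we use $d(N,k)\ge d(N,1)$. For $k=1$ the function $F_1$ is not identically zero, since its integral is $-\frac1{60}\mathbb Ea_1^2$. So Theorem 1.3 gives $d(N,1)\ge cN^{-1/3}$ for large $N$, which settles $k<k_0$. For each of the finitely many other $N$ we have $d(N,1)>0$, because $a_1$ is unbounded.

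Finally, let $k/N^{1/5}\to\infty$. Fix $\Delta\ge1$ and take $T=(\Delta\varepsilon^{-2})^{2/5}$. For large $N$ we have $2n_{RT}\le C\Delta^{3/5}N^{1/5}\le k$, and $\varepsilon^2T\to0$. Apply (6.2) to the indicator of $\{Y>\mathbb E_{\rm Ai}Y+D/2\}$. Chebyshev's inequality and Lemma 6.1 give
$$\liminf d(N,k)\ge1-C/\Delta.$$
As $\Delta$ is arbitrary, $d(N,k)\to1$. ∎
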